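# The Cardy formula below the Hawking–Page transition

Claude

*Autonomous unpublished manuscript*

**Abstract**

In large $c$ CFTs with a sparse light spectrum, the Cardy formula is known to give the entropy of BTZ black holes down to the Hawking–Page transition. We extend it below the transition. If the number of light states grows no faster than $\exp(4\pi s\sqrt{h\tilde h})$ with $s<1$, the formula holds at leading order in $c$ whenever $r_+^2-r_-^2>s^2\ell^2$ and $\cosh(\pi r_+/\ell)-\cosh(\pi r_-/\ell)>2$. The same method shows that every unitary CFT has a nonvacuum primary of dimension at most $\frac c{12}+\frac{c}{3\pi^2}\ln^2(1+\sqrt2)+o(c)\approx c/9.127$. Both results are the best that follow from positivity and invariance under $\tau\to-1/\tau$.

## 1. Introduction

Most microscopic computations of black hole entropy rest on the agreement between the entropy of a BTZ black hole and the Cardy formula [1,2]. For equal central charges this formula reads

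$$S=2\pi\sqrt{\frac c6\Big(h-\frac c{24}\Big)}+2\pi\sqrt{\frac c6\Big(\tilde h-\frac c{24}\Big)}=\frac{\pi c}{6}(P+\tilde P),\tag{1.1}$$

where $h=\frac c{24}(1+P^2)$ and $\tilde h=\frac c{24}(1+\tilde P^2)$. In terms of the horizon radii, $P=(r_+-r_-)/\ell$ and $\tilde P=(r_++r_-)/\ell$. Kraus's lectures [3] derive (1.1) for a general higher derivative theory from the high temperature limit of the partition function.

Semiclassical gravity concerns a different limit, in which $c\to\infty$ with $P$ and $\tilde P$ fixed. Hartman, Keller and Stoica [4] studied it for CFTs with a sparse light spectrum. Their work, completed for rotating black holes by Dey, Pal and Qiao [5], establishes (1.1) for $P\tilde P>1$. The boundary of this region is the Hawking–Page transition. Smaller black holes never dominate the canonical ensemble, so the free energy does not determine their entropy.

We will reach these black holes by changing the ensemble. Suppose that the number of light states is bounded by $\exp(4\pi s\sqrt{h\tilde h})$. The case $s=1$ is that of [4,5], while a gas of weakly coupled particles has $s=0$. For $0\le s<1$ we will show that (1.1) holds at leading order in $c$ whenever

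$$P\tilde P>s^2,\qquad \sinh\frac{\pi P}2\,\sinh\frac{\pi\tilde P}2>1.\tag{1.2}$$

Without rotation this says $r_+>\max(s,s_*)\,\ell$, where

$$s_*=\frac2\pi\ln(1+\sqrt2)\approx0.5611.\tag{1.3}$$

For $s\le s_*$ the threshold energy therefore drops from $c/12$ to about $0.315\,c/12$. For $s=0$ and large $\tilde P$, the requirement $P>1/\tilde P$ is replaced by $P\gtrsim\frac4\pi e^{-\pi\tilde P/2}$.

The argument also bounds the dimension $\Delta_1$ of the lightest nonvacuum Virasoro primary, with no sparseness assumption:

$$\limsup_{c\to\infty}\frac{\Delta_1}{c}\le\frac{1+s_*^2}{12}\approx\frac1{9.127}.\tag{1.4}$$

The first bound of this kind was Hellerman's $c/6$ [6]. The best analytic bound has been $c/8.503$ [7], and extrapolation of numerical data suggested about $c/9.1$ [8]; see [9] for the recent status. We will show that neither (1.2) nor (1.4) can be improved using positivity and $\tau\to-1/\tau$ alone. Thus (1.4) is the exact value of the constant estimated in [8].

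In section 2 we state the assumptions and results precisely. In section 3 we deform the Boltzmann weight in a way that preserves modular invariance at large $c$, which is the main new ingredient. Section 4 uses the deformed ensemble to derive (1.2) and (1.4). Section 5 constructs spectra showing that they are optimal.

*Related work:* For elliptic genera, the Farey tail expansion fixes all degeneracies in terms of the polar ones [10], but no such formula holds for a general partition function. Rigorous forms of the Cardy formula at large energy or large spin appear in [11]. Chang, Liu and Ma [12] construct particular modular invariant spectra with BTZ entropy at all positive $\Delta/c-1/12$, and others whose gap exceeds $c/12$ by a small multiple of $c$. Our concern is with what holds in every sparse spectrum.

Among the tools, the reading of modular invariance as a Fourier summation formula comes from [7,13], and the division into light and heavy states from [4,5]. We also use standard methods from large deviations [14], potential theory [15] and the theory of uncertainty principles [16]. Blaschke products enter the modular bootstrap in a different way in [9].

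## 2. Spectra at large central charge

### 2.1. Partition function and entropy

Set $\tau=iy$ and $\bar\tau=-i\tilde y$, with $y,\tilde y>0$ independent. Define

$$\kappa=\frac{\pi c}{12},\qquad u=\frac{24h}c-1,\qquad\tilde u=\frac{24\tilde h}c-1 .$$

The partition function is

$$Z(y,\tilde y)=\int e^{-\kappa(yu+\tilde y\tilde u)}\,d\mu(u,\tilde u),\tag{2.1}$$

where $\mu$ counts all states. We call a spectrum *admissible* if $\mu$ is a positive measure on $[-1,\infty)^2$ containing the vacuum at $(-1,-1)$, the integral (2.1) converges, and

$$Z(y,\tilde y)=Z(1/y,1/\tilde y).\tag{2.2}$$

Every compact unitary modular invariant CFT with $c=\tilde c$ qualifies.

Given a sequence of admissible spectra with $c\to\infty$, we define the entropy function

$$\sigma(u,\tilde u)=\lim_{\delta\to0}\,\limsup_{c\to\infty}\,\frac1\kappa\ln\mu\big(B_\delta(u,\tilde u)\big),\tag{2.3}$$

where $B_\delta$ is a ball of radius $\delta$. This function is upper semicontinuous. We say that the Cardy formula holds at $(P,\tilde P)$ if

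$$\sigma(P^2,\tilde P^2)=2P+2\tilde P\tag{2.4}$$

and the same value results when $\limsup$ is replaced by $\liminf$. This is (1.1) up to $o(c)$.

### 2.2. Sparseness and statement of results

The light region $\mathcal L$ consists of the points with $\min(u,\tilde u)<0$, together with the threshold point $(0,0)$. A sequence is *$s$-sparse* if

$$\sigma(u,\tilde u)\le2s\sqrt{(1+u)(1+\tilde u)}\quad\text{on }\mathcal L.\tag{2.5}$$

This is the bound $\exp(4\pi s\sqrt{h\tilde h})$ of the introduction.

There is also a spin-summed version, which uses (2.2) only at $y=\tilde y$. It has a single variable $u=12\Delta/c-1$, with $\kappa=\pi c/6$ and with $\sigma(u)$ defined as in (2.3).

We will establish the following for $0\le s<1$ and $P,\tilde P>0$.

**(A)** In every $s$-sparse sequence, the Cardy formula holds throughout the region (1.2).

**(B)** Suppose only that $\sigma(u)\le s(1+u)$ for $u\le0$, which means growth at most $e^{2\pi s\Delta}$ up to $\Delta=c/12$. Then the spin-summed Cardy formula $\sigma(P^2)=2P$ holds for $P>\max(s,s_*)$.

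**(C)** The bound (1.4) holds for every sequence of admissible spectra built from Virasoro characters.

**(D)** If either inequality in (1.2) is strictly reversed, the Cardy formula fails at $(P,\tilde P)$ in some $s$-sparse sequence. The constants in (B) and (C) are also optimal among admissible spectra.

### 2.3. A first bound on the number of states

We need a crude bound to control high energies. It follows from the argument of [4]. Here and below, $C$ denotes constants independent of $\kappa$.

The compact triangle $u+\tilde u\le0$ lies in $\mathcal L$. By (2.5), there is therefore a $\delta>0$ with $\mu(u+\tilde u\le\delta)\le e^{C\kappa}$. For $v=u+\tilde u>\delta$ and large $\kappa$ we have $e^{-2\kappa v}\le\frac12e^{-\kappa v/2}$. Hence

$$Z(\tfrac12,\tfrac12)=Z(2,2)\le e^{C\kappa}+\tfrac12Z(\tfrac12,\tfrac12),$$

which gives $Z(\frac12,\frac12)\le e^{C\kappa}$. For $X,\tilde X\ge1$, the bounds $u,\tilde u\ge-1$ imply

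$$Z(1/X,1/\tilde X)=Z(X,\tilde X)\le e^{\kappa(X+\tilde X)}Z(\tfrac12,\tfrac12).$$

It follows that

$$\mu(u\le X^2,\ \tilde u\le\tilde X^2)\le e^{\kappa(C+2X+2\tilde X)}.\tag{2.6}$$

Now let $V$ be continuous, with $V\ge2b'(|u|^{1/2}+|\tilde u|^{1/2})-C$ for some $b'>1$. By (2.6), only a compact set matters in $\int e^{-\kappa V}d\mu$. Covering that set by small balls gives the Laplace principle

$$\limsup_{c\to\infty}\frac1\kappa\ln\int e^{-\kappa V}d\mu=\max\,(\sigma-V).\tag{2.7}$$

The maximum is finite and is attained.

## 3. Deformed Boltzmann weights

### 3.1. Modular invariance as a Fourier transform

Write $u=x^2$, so that $x$ lies in $\Sigma=\mathbb R\cup i[-1,1]$. Even functions of $x$ will be regarded as functions of $u$. Define

$$\hat f(\xi)=\sqrt{\frac\kappa\pi}\int_{\mathbb R}f(x)\,e^{-2i\kappa x\xi}\,dx .$$

This maps $e^{-\kappa yx^2}$ to $y^{-1/2}e^{-\kappa\xi^2/y}$.

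To supply the factor $y^{-1/2}$, we multiply $Z$ by $\theta(y)\theta(\tilde y)$, where $\theta(y)=\sum_n e^{-\pi n^2y}=y^{-1/2}\theta(1/y)$. This replaces $\mu$ by the sum $\mu'$ of its translates by $(\pi n^2/\kappa,\pi\tilde n^2/\kappa)$. Equation (2.2) becomes

$$\int F\,d\mu'=\int\hat F\,d\mu'\tag{3.1}$$

for $F=e^{-\kappa(yx^2+\tilde y\tilde x^2)}$.

Only $O(\kappa X\tilde X)$ translates meet the region in (2.6). Thus (2.7) also applies to $\mu'$, whose entropy function obeys

$$\sigma'(u,\tilde u)\le\max_{v\le u,\ \tilde v\le\tilde u}\sigma(v,\tilde v).\tag{3.2}$$

We need (3.1) for $F=f(x)\tilde f(\tilde x)$, where each factor has the form

$$f(z)=e^{-\kappa\gamma z^2}B(z),\qquad\gamma>0,\tag{3.3}$$

with $B$ even, bounded and holomorphic on a strip $|{\rm Im}\,z|\le b'$, $b'>1$. This extension takes three steps, all at fixed $\kappa$.

First, differentiating in $y$ and $\tilde y$ gives (3.1) for factors $x^{2j}e^{-\kappa yx^2}$. Second, it holds for factors $e^{-\kappa yx^2}\cos2\kappa ax$, because both sides are entire in $a$ and have the same Taylor coefficients. Third, put $y=\gamma/2$ and $g=e^{-\kappa yz^2}B$. Shifting the contour gives $\hat g(a)=O(e^{-2\kappa b'|a|})$, so on $\Sigma$

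$$f(x)=\sqrt{\frac\kappa\pi}\int\hat g(a)\,e^{-\kappa yx^2}\cos(2\kappa ax)\,da .$$

The kernel in this integral is bounded by $e^{-\kappa yu+2\kappa|a|}$. Its transform is $\frac1{2\sqrt y}\sum_\pm e^{-\kappa(x\pm a)^2/y}$, whose absolute value integrates against $|\hat g(a)|$ to $O(e^{-2\kappa b'|x|})$. By (2.6), Fubini's theorem applies to both sides of (3.1), and the extension follows.

### 3.2. The weights

Fix $\alpha>0$ and let $b=\pi/2\alpha$. Until section 5 we take $\alpha<\pi/2$, so that $b>1$. For $m>0$ define

$$\psi_m(z)={\rm Re}\ \frac2\alpha\int_0^z\arcsin\Big(\frac{\sinh\alpha w}{m}\Big)\,dw,\qquad|{\rm Im}\,z|\le b.\tag{3.4}$$

We use the principal branch. The integrand is holomorphic inside the strip except on two real cuts, where $\sinh\alpha|x|\ge m$. The function $\psi_m$ is continuous, harmonic off the cuts, and invariant under $z\to-z$ and $z\to\bar z$. For $0\le t\le b$ we also define

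$$p_m(t)=\frac1\alpha\,{\rm arcsinh}(m\sin\alpha t),\qquad T_m(t)=2\int_0^tp_m(t')\,dt' .\tag{3.5}$$

The function $p_m$ is increasing and concave in $t$, and increasing in $m$.

We will use $e^{-\kappa\psi_m(x)}$ in place of the Boltzmann weight. As $\alpha\to0$ we have $\psi_m\to x^2/m$, so $m$ plays the role of temperature. The following properties will be needed.

**Horizontal lines.** The real parts of $\sinh\alpha w$ and of its arcsine in (3.4) are nonnegative for ${\rm Re}\,w\ge0$, and vanish on the edges of the strip. Together with direct evaluation on the imaginary axis, this gives

$$\psi_m(x+it)\ge\psi_m(it)=-T_{1/m}(|t|),\tag{3.6}$$

with equality when $|t|=b$. We also have $\psi_m(x+it)\le2b|x|$ and $|\nabla\psi_m|\le C(1+|x|)$.

**Legendre transform.** On the positive real axis, $\psi_m'=2t$ at $x=p_m(t)$, and $\psi_m'=2b$ on the cut. For real $x$ we therefore have

$$\psi_m(x)=\max_{0\le t\le b}\big[2t|x|-T_m(t)\big],\qquad T_m(t)=\max_{x\in\mathbb R}\big[2tx-\psi_m(x)\big].\tag{3.7}$$

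In particular $\psi_m(x)=2b|x|-T_m(b)$ on the cuts.

Equations (3.6) and (3.7) show that $\psi_m$ is increasing in $u=x^2$ on $\Sigma$, and continuous in $m$ uniformly on $\Sigma$. For real $x\ne0$ it is strictly decreasing in $m$.

**Potential representation.** The jump in the normal derivative across the cuts gives $-\nabla^2\psi_m=2\pi\nu$, where $\nu$ is the positive measure on the cuts

$$d\nu(a)=\frac2{\pi\alpha}\,{\rm arccosh}\Big(\frac{\sinh\alpha|a|}m\Big)\,da .$$

Using the Green function of the strip, we obtain

$$-\psi_m(z)=T_{1/m}(b)+\int\ln\Big|\tanh\frac\alpha2(z-a)\Big|\,d\nu(a).\tag{3.8}$$

Indeed, the difference of the two sides is harmonic in the strip, vanishes on its edges and grows at most linearly. It is therefore zero.

The use of these weights can be seen from (3.7). Against the Cardy density $e^{2\kappa x}$, the weight $e^{-\kappa\psi_m}$ selects

$$x=P_m\equiv p_m(1).$$

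At the self-dual temperature $m=1$, this is the Hawking–Page value $1$ when $\alpha\to0$. It tends to $s_*$ when $\alpha\to\pi/2$.

### 3.3. Test functions

Because of the cuts, we cannot insert $e^{-\kappa\psi_m}$ into (3.1). We will replace the cuts by rows of zeros.

Given $\epsilon>0$ and $R>1$, we claim that for all large $\kappa$ there is a function $f$ of the form (3.3), positive on $\Sigma$, such that

$$\begin{aligned}f(x)&\ge e^{-\kappa[\psi_m(x)+\epsilon]}&&\text{for }x\in\Sigma,\ |x|\le R,\\ |\hat f(x)|&\le e^{-\kappa[\psi_{1/m}(x)-\epsilon-\epsilon|x|]}&&\text{for all }x\in\Sigma.\end{aligned}\tag{3.9}$$

Choose a small $\gamma<b-1$ and then a large $L$, both independent of $\kappa$. In this subsection $C$ depends only on $\alpha$ and $m$. Let $a_j\in(0,L]$ be the points at which $\frac\kappa2\nu([0,a_j])=j$, for $j=1,2,\dots$. In (3.3) take

$$B(z)=e^{\kappa T_{1/m}(b)}\prod_j\prod_{\pm,\pm}\tanh\frac\alpha2(z\pm a_j\pm i\gamma).\tag{3.10}$$

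For each $j$, the product over the four choices of sign is even, and is positive on both axes. Every factor has modulus at most one for $|{\rm Im}\,z|\le b-\gamma$.

The function $\kappa^{-1}\ln|B(z)|$ is a Riemann sum for the average of (3.8) at $z+i\gamma$ and $z-i\gamma$, with the integral cut off at $|a|=L$. Write $z=x+it$ and consider the rectangle $|x|\le L/2$, $|t|\le b-\gamma$. There the cutoff changes the integral by $O(Le^{-\alpha L/2})$, which is less than $\gamma$ for large $L$. The shifts by $\pm i\gamma$ change $\psi_m$ by at most $C\gamma(1+|x|)$.

On the part of $\Sigma$ in the rectangle, the Riemann sums converge uniformly, because the zeros stay a fixed distance away. This gives the first line of (3.9) once $\gamma$ is small enough.

For an upper bound on the whole rectangle, replace the logarithm by $\max(\ln,-M)$. The Riemann sums then converge uniformly. Since $\nu$ has bounded density on $[-L,L]$, the change in the integral tends to zero uniformly as $M\to\infty$. For large $\kappa$ we thus have

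$$\kappa^{-1}\ln|B(z)|\le-\psi_m(z)+C\gamma(1+|x|)$$

on the rectangle. For $|x|>L/2$ we use instead

$$\kappa^{-1}\ln|B(z)|\le T_{1/m}(b)\le-\psi_m(z)+\tfrac14\gamma x^2,$$

which holds for large $L$ because $\psi_m\le2b|x|$. Including the Gaussian factor, we find

$$|f(x+it)|\le e^{-\kappa[\psi_m(x+it)+\frac12\gamma x^2-C\gamma]},\qquad|t|\le b-\gamma.\tag{3.11}$$

For real $\xi\ge0$, move the contour of the Fourier integral to ${\rm Im}\,z=-t$. By (3.6) and (3.11),

$$|\hat f(\xi)|\le\sqrt{2/\gamma}\ e^{-\kappa[2t\xi-T_{1/m}(t)-C\gamma]}.$$

By (3.7), the maximum of $2t\xi-T_{1/m}(t)$ over $0\le t\le b-\gamma$ is at least $\psi_{1/m}(\xi)-2\gamma\xi$.

For $\xi=it$ with $0\le t\le1$, keep the contour on the real axis. The second formula in (3.7) gives

$$|\hat f(it)|\le\sqrt{2/\gamma}\ e^{\kappa[T_m(t)+C\gamma]},$$

and $T_m(t)=-\psi_{1/m}(it)$. For small $\gamma$, these two estimates prove the second line of (3.9).

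### 3.4. Modular invariance of the deformed free energy

Define

$$W(m,\tilde m)=\max_{x,\tilde x\in\Sigma}\big[\sigma(x^2,\tilde x^2)-\psi_m(x)-\psi_{\tilde m}(\tilde x)\big].\tag{3.12}$$

By (2.7), this is the exponential growth rate of the deformed partition function. We now show that

$$W(m,\tilde m)=W(1/m,1/\tilde m).\tag{3.13}$$

Choose $R$ so that the maximum in (3.12) is attained at $|x|,|\tilde x|<R$. Let $F=f\tilde f$ be the product of the test functions for $m$ and $\tilde m$. Since $F>0$ and $\mu\le\mu'$, equation (3.1) gives $\int F\,d\mu\le\int|\hat F|\,d\mu'$. Applying (3.9) and the Laplace principle, we get

$$W(m,\tilde m)-2\epsilon\le\max\big[\sigma'-\psi_{1/m}(x)-\psi_{1/\tilde m}(\tilde x)+\epsilon(2+|x|+|\tilde x|)\big].$$

Since $b>1$, the maximizers on the right stay bounded as $\epsilon\to0$, so we may set $\epsilon=0$. The weights increase with $u$ and $\tilde u$, so (3.2) lets us replace $\sigma'$ by $\sigma$. This proves $W(m,\tilde m)\le W(1/m,1/\tilde m)$. Inverting $m$ and $\tilde m$ gives the opposite inequality.

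Sparseness entered this derivation only through (2.6).

## 4. Black hole entropy

It is convenient to measure the weights relative to the vacuum, by defining

$$\chi_m(x)=\psi_m(x)+T_{1/m}(1).$$

On the imaginary segment, $\chi_m(it)=2\int_{|t|}^1p_{1/m}$. In particular $\chi_m(i)=0$, and $\chi_m$ is nonincreasing in $m$ on all of $\Sigma$.

### 4.1. Light states

Suppose that $\alpha$ and $m$ satisfy

$$P_mP_{1/m}\ge s^2.\tag{4.1}$$

We first show that an $s$-sparse sequence obeys

$$\sigma\le\chi_m(x)+\chi_{1/m}(\tilde x)\qquad\text{and}\qquad\sigma\le\chi_{1/m}(x)+\chi_m(\tilde x)\tag{4.2}$$

on $\mathcal L$. The assumptions are symmetric under $m\to1/m$ and under $u\leftrightarrow\tilde u$. It is therefore enough to prove the first inequality for $u\le0$.

Concavity gives $p_m(t)\ge tP_m$ for $t\le1$. Hence

$$\chi_m(x)\ge P_{1/m}(1+u)\qquad\text{for }u\le0.\tag{4.3}$$

If also $\tilde u\le0$, then $\chi_{1/m}(\tilde x)\ge P_m(1+\tilde u)$. The claim then follows from (2.5), (4.1) and the inequality of arithmetic and geometric means.

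If $\tilde x>0$ is real, it suffices by (2.5) and (4.3) to show that $H\le\chi_{1/m}$, where

$$H(\tilde x)=\max_{0\le X\le1}\big[2sX\sqrt{1+\tilde x^2}-P_{1/m}X^2\big].$$

At the origin, $H(0)\le s^2/P_{1/m}\le P_m\le\chi_{1/m}(0)$. The maximum is attained at $X=\min(1,s\sqrt{1+\tilde x^2}/P_{1/m})$, so

$$H'(\tilde x)\le\min(2,\,2P_m\tilde x).$$

On the other hand, (3.4) gives $\chi_{1/m}'(\tilde x)\ge\min(2b,2m\tilde x)$. Since $b>1$ and $m\ge P_m$, we conclude that $H\le\chi_{1/m}$.

### 4.2. Vacuum dominance

We next show that (4.2) holds everywhere. Let

$$A=T_m(1)+T_{1/m}(1),\qquad w=W(m,1/m)=W(1/m,m).$$

The assertion is that $w\le A$. Suppose instead that $w>A$.

By section 4.1, the maximum defining $W(m,1/m)$ is then attained outside $\mathcal L$. At that point $x$ and $\tilde x$ are real and not both zero. Raising both temperatures strictly increases its contribution, so

$$W(\lambda m,\lambda/m)>w\qquad\text{for }\lambda>1.\tag{4.4}$$

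By (3.13), the left side equals $W(1/\lambda m,\,m/\lambda)$, in which both temperatures have been lowered from $(1/m,m)$. Points with real $x$ and $\tilde x$ contribute at most $w$ to this maximum. Points of $\mathcal L$ contribute at most $A+o(1)$ as $\lambda\to1$, by section 4.1 and uniform continuity in $m$.

For $\lambda$ close to one we therefore have $W(1/\lambda m,m/\lambda)\le w$, contradicting (4.4). So (4.2) holds everywhere.

### 4.3. The Cardy formula

Take $n>m$ and $\tilde n>1/m$. The second inequality of (4.2) and the monotonicity of $\chi$ give $\sigma\le\chi_{1/n}(x)+\chi_{1/\tilde n}(\tilde x)$, with equality at the vacuum. The vacuum thus dominates $W(1/n,1/\tilde n)$, and (3.13) yields

$$W(n,\tilde n)=T_n(1)+T_{\tilde n}(1).\tag{4.5}$$

This is the deformed version of the black hole free energy.

Let $(x,\tilde x)$ be a point at which the maximum defining $W(n,\tilde n)$ is attained. Since (4.5) holds on an open set of temperatures, the function $n'\mapsto\psi_{n'}(x)+T_{n'}(1)$ has a local minimum at $n'=n$. For imaginary $x$ this function has positive derivative, so $x$ must be real.

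For real $x$, (3.7) gives $\partial_n\psi_n(x)=-\partial_nT_n(t)$, where $t$ is the unique maximizer in the first formula of (3.7). Stationarity therefore requires $\partial_nT_n(t)=\partial_nT_n(1)$. But $\partial_nT_n(t)$ is strictly increasing in $t$, so $t=1$ and $|x|=P_n$. In the same way $|\tilde x|=P_{\tilde n}$. Hence

$$\sigma(P_n^2,P_{\tilde n}^2)=T_n(1)+\psi_n(P_n)+T_{\tilde n}(1)+\psi_{\tilde n}(P_{\tilde n})=2P_n+2P_{\tilde n}.\tag{4.6}$$

This proves (2.4) for all $P>P_m$ and $\tilde P>P_{1/m}$. Every subsequence is again $s$-sparse and gives the same value, so $\limsup$ may be replaced by $\liminf$.

It remains to choose $\alpha$ and $m$. Given a point of the region (1.2), scale it down to a point $(P',\tilde P')$ that still obeys (1.2) and has $P'\tilde P'<1$. If $P\tilde P\le1$, any small rescaling will do. Otherwise take $P'\tilde P'$ just below one, and use $\sinh v\ge v$. The function

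$$\frac{\sinh\alpha P'\,\sinh\alpha\tilde P'}{\sin^2\alpha}$$

tends to $P'\tilde P'<1$ as $\alpha\to0$, and exceeds one at $\alpha=\pi/2$. Choose $\alpha$ in between so that it equals one, and put $m=\sinh\alpha P'/\sin\alpha$. Then $P_m=P'<P$ and $P_{1/m}=\tilde P'<\tilde P$, and (4.1) holds. This proves (A).

### 4.4. Summing over spins, and the gap

Sections 2.3 and 3 apply unchanged with the tilded variable omitted, and give $W(m)=W(1/m)$.

Let $P>\max(s,s_*)$. As $\alpha$ runs over $(0,\pi/2)$, the quantity $P_1=\alpha^{-1}{\rm arcsinh}(\sin\alpha)$ takes every value in $(s_*,1)$. We can therefore arrange that $s\le P_1<P$. The hypothesis of (B) and (4.3) then give $\sigma\le\chi_1$ for $u\le0$.

The argument of section 4.2, with $m=1$ and $A=T_1(1)$, extends this bound to all $u$. Hence $W(n)=T_n(1)$ for $n>1$, and the argument of section 4.3 gives $\sigma(P^2)=2P$. This proves (B).

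Now suppose that a sequence of spectra has $\Delta_1\ge\frac c{12}(1+P_0^2)$ with $P_0>s_*$. Below this dimension there are only vacuum descendants, whose number is $e^{O(\sqrt c)}$. Thus $\sigma(u)\le0$ for $u<P_0^2$, and (B) applies with $s=0$. It gives $\sigma(P^2)=2P>0$ for $s_*<P<P_0$, which is a contradiction. This proves (C).

## 5. Spectra that violate the Cardy formula

We now prove (D), using positive combinations of Virasoro characters. In this section $\kappa=\pi(c-1)/12$, and a primary is labelled by $x^2=24h/(c-1)-1$. These shifts do not affect $\sigma$.

A nonvacuum primary contributes

$$\Gamma(x,\tilde x)=e^{-\kappa(yx^2+\tilde y\tilde x^2)}$$

to $\eta(iy)\eta(i\tilde y)Z$. The vacuum contributes $v(\Gamma)$, where

$$v(g)=g(i,i)-g(iq,i)-g(i,iq)+g(iq,iq),\qquad q^2=1-2\pi/\kappa .$$

Let $\mathcal G$ be the real span of the functions $\Gamma-\hat\Gamma$. Condition (2.2) says that the vacuum and the other primaries together sum to zero on every $g\in\mathcal G$.

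The modular image of the vacuum is given by $v(\hat g)=\int_{\mathbb R^2}g\rho$, where

$$\rho=\rho_0(x)\rho_0(\tilde x),\qquad\rho_0(x)=\sqrt{\kappa/\pi}\,(\cosh2\kappa x-\cosh2\kappa qx)\ge0.\tag{5.1}$$

The vacuum together with the density $\rho$ is thus an admissible spectrum. We will modify it in two ways.

### 5.1. Adding light states

Suppose that $P\tilde P<s^2$. For small $\epsilon>0$, put $t^2=1-\epsilon\tilde P$ and $\tilde t^2=1-\epsilon P$. Add $N=\exp(2\kappa s\epsilon\sqrt{P\tilde P})$ primaries at $(it,i\tilde t)$, together with their modular image

$$N\,\frac\kappa\pi\cosh(2\kappa tx)\cosh(2\kappa\tilde t\tilde x).$$

The result is admissible. It is also $s$-sparse, because descendants have entropy $o(c)$ and the right side of (2.5) is increasing. But

$$\sigma(P^2,\tilde P^2)\ge2P+2\tilde P+2\epsilon\sqrt{P\tilde P}\,\Big(s-\sqrt{P\tilde P}\Big)+O(\epsilon^2),$$

which exceeds the Cardy value. The first condition in (1.2) is therefore needed. Taking $P=\tilde P$ shows the same for the condition $P>s$ in (B).

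### 5.2. An uncertainty principle

Let $K$ be a compact subset of the region $|\sinh(\pi x/2)\sinh(\pi\tilde x/2)|<1$ in $\mathbb R^2$. We claim that for large $\kappa$

$$\int_K|g|\rho\le\int_{K^c}|g|\rho\qquad\text{for all }g\in\mathcal G.\tag{5.2}$$

Each $g\in\mathcal G$ is entire, is even in each variable, and obeys $\hat g=-g$. Normalize it so that $\int|g|\rho=1$.

**Pointwise bounds.** For $x\ge0$, take the disc of radius $\frac12$ about $x$ and remove the segment $J=[x+\gamma,x+2\gamma]$. The harmonic measure of $J$ seen from $x$ has a mass $\omega$ that is independent of $x$ and tends to one as $\gamma\to0$. Its density has only inverse square root singularities, and so lies in $L^{4/3}$.

Put $\epsilon=1-\omega^2$ and $b=1-2\epsilon$, with $\gamma$ small enough that $b>\frac12$. Let $M<\infty$ be the supremum of $|g|$ on $|{\rm Im}\,z|,|{\rm Im}\,\tilde z|\le b$. We use the subharmonicity of $\ln|g|$ in each variable, followed by the Jensen and Hölder inequalities applied to $|g|^{1/4}$. This gives

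$$|g(x,\tilde x)|\le CM^\epsilon\Big(\int_{J\times\tilde J}|g|\Big)^{1-\epsilon},$$

where $C$ depends only on $\gamma$. Since $\kappa(1-q)\ge\pi$, we have $\rho_0\ge C^{-1}e^{2\kappa x}$ on $J$. Therefore

$$|g(x,\tilde x)|\le CM^\epsilon e^{-2\kappa(1-\epsilon)(|x|+|\tilde x|)}\quad\text{on }\mathbb R^2 .$$

Inserting this into the Fourier integral for $g=-\hat g$ gives $M\le CM^\epsilon$. Hence

$$|g|\le C\ \ \text{for }|{\rm Im}\,z|,|{\rm Im}\,\tilde z|\le b,\qquad|g|\le Ce^{-2\kappa b(|x|+|\tilde x|)}\ \ \text{on }\mathbb R^2.\tag{5.3}$$

**Maximum principle.** We now use the weights of section 3.2 with $\alpha=\pi/2b$. Given $(x,\tilde x)\in K$, put $m=\cosh\alpha x/\cosh\alpha\tilde x$. The complex curve

$$\cosh\alpha z=\zeta=m\cosh\alpha\tilde z,\qquad{\rm Re}\,\zeta>0,$$

lies in the product of the two strips and passes through $(x,\tilde x)$. It determines $z$ and $\tilde z$ up to sign, so $g$ is a holomorphic function of $\zeta$.

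On this curve the cuts of $\psi_m(z)$ and of $\psi_{1/m}(\tilde z)$ coincide: both are the ray $\zeta\ge\sqrt{1+m^2}$. The function

$$\Phi=\psi_m(z)+\psi_{1/m}(\tilde z)+T_m(b)+T_{1/m}(b)$$

is harmonic off this ray, and grows at most logarithmically in $\zeta$. By (3.6) it vanishes on the imaginary $\zeta$ axis. By (3.7) it equals $2b(|z|+|\tilde z|)$ on the ray.

Thus (5.3) says that $\ln|g|+\kappa\Phi\le\ln C$ on the boundary of the slit half plane. The Phragmén–Lindelöf principle extends this bound to the interior, so

$$|g(x,\tilde x)|\le Ce^{-\kappa\Phi(x,\tilde x)}.$$

By (3.7), $\Phi>2b(|x|+|\tilde x|)$ provided that $x$ is off the cut, meaning $\sinh\alpha|x|<m$. For our choice of $m$, this condition is exactly

$$|\sinh\alpha x\,\sinh\alpha\tilde x|<1 .$$

At $b=1$ it holds on all of $K$. By compactness and continuity in $b$, there is a $\delta>0$ such that $\Phi\ge2(|x|+|\tilde x|)+\delta$ on $K$ once $\epsilon$ is small. Since $\rho\le\kappa e^{2\kappa(|x|+|\tilde x|)}$, we find

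$$\int_K|g|\rho\le C\kappa e^{-\delta\kappa}.$$

This is less than $\frac12$ for large $\kappa$, which proves (5.2).

### 5.3. Removing the small black holes

By (5.2), the map $g\mapsto\int_Kg\rho$ is a linear functional of norm at most one on $\mathcal G$, viewed as a subspace of $L^1(K^c,\rho)$. The Hahn–Banach theorem provides a real function $\phi$ with $|\phi|\le1$ and

$$\int_Kg\rho=\int_{K^c}g\,\phi\,\rho\qquad\text{for all }g\in\mathcal G.$$

Take the density of primaries to be $(1+\phi)\rho$ on $K^c$ and zero on $K$. This density is nonnegative and at most $2\rho$. Moreover

$$v(g)+\int_{K^c}g\,(1+\phi)\rho=v(g)+v(\hat g)=0 .$$

We have obtained an admissible spectrum whose nonvacuum primaries all have real $(x,\tilde x)$ outside $K$. If $K$ contains a neighborhood of the origin, the resulting sequence is $0$-sparse.

Suppose that the second inequality in (1.2) is strictly reversed. Take $K$ to be a rectangle slightly larger than $|x|\le P$, $|\tilde x|\le\tilde P$. Only vacuum descendants then contribute at $(P^2,\tilde P^2)$, so $\sigma\le0$ there and the Cardy formula fails.

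Finally, take $K$ to be the disc $x^2+\tilde x^2\le2P^2$, with $P<s_*$. The product formula for $\sinh$ shows that $\ln\sinh(\pi\sqrt u/2)$ is concave in $u$. On the disc we therefore have

$$|\sinh(\pi x/2)\sinh(\pi\tilde x/2)|\le\sinh^2(\pi P/2)<1,$$

so the construction applies. The spectrum has $\Delta_1\ge\frac{c-1}{12}(1+P^2)$. Letting $P\to s_*$ shows that the constant $s_*$ in (B) and (C) is optimal. This completes the proof of (D).

## 6. Conclusion

The Hawking–Page transition marks the limit of the canonical ensemble, but the Cardy formula remains universal below it as soon as the light spectrum is sparser than the bound of [4]. A deformed ensemble, modular invariant at large $c$, establishes the formula in the region (1.2). It also determines the largest gap compatible with positivity and $\tau\to-1/\tau$.

Several questions remain. We never used invariance under $\tau\to\tau+1$, and the spectra of section 5 are continuous and do not have quantized spin. Statements (A) to (C) hold for actual CFTs, but the full modular group or other consistency conditions might strengthen them. With integer spins and degeneracies, the construction of [12] and our bound place the optimal value of $\Delta_1/c$ above $1/12$ and at most $(1+s_*^2)/12$.

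We have also worked at leading order in $c$, with equal central charges and without chemical potentials. It would be useful to treat the charged black holes and the subleading corrections discussed in [3]. One would also like to know the value of $s$ in string constructions. Free symmetric orbifolds have $s=1$ [4], and we have not determined $s$ at their supergravity points.
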